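# Delocalisation of interfaces in the $\Phi^4_3$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interface between the two phases of the $\Phi^4_3$ model is rough, for every coupling constant and every mass. Under Dobrushin boundary conditions at distance $\ell$, the mean field is $O((\log\ell)^{-1/2})$ on bounded sets, which is the order predicted by capillary wave theory. As a consequence, the Dobrushin states converge to a translation invariant measure. This is the opposite of what happens for three-dimensional lattice models at low temperature.

**Mathematics Subject Classification:** 60H15, 81T08, 82B24

**Keywords:** $\Phi^4_3$ model, stochastic quantisation, Dobrushin states, capillary waves, reflection positivity, correlation inequalities

## 1 Introduction

On the torus $\mathbb T_L=(\mathbb R/L\mathbb Z)^3$, the $\Phi^4_3$ field with coupling $\lambda>0$, mass parameter $m\in\mathbb R$ and bounded external field $h$ is formally the probability measure
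$$\mu_{L,h}(d\phi)\propto\exp\Big(-\int\big(\tfrac12|\nabla\phi|^2+\tfrac m2\phi^2+\tfrac\lambda4\phi^4-h\phi\big)dx\Big)\prod_x d\phi(x).\tag{1.1}$$
Parisi and Wu [PW81] proposed to view such Gibbs states as the equilibria of a Langevin equation driven by space-time white noise $\xi$:
$$\partial_t\Phi=\Delta\Phi-m\Phi-\lambda\Phi^3+h+\sqrt2\,\xi.\tag{1.2}$$
Both formulas require renormalisation. For $h=0$, equation (1.2) was solved in [Hai14, CC18, MW17]. Zhu and Zhu [ZZ18] associated a Dirichlet form with the solution, with (1.1) as symmetrising measure, and used it to study recurrence and the Poincaré inequality. On a torus the equilibrium is unique [HS22]. The remaining question of the programme is which equilibria appear in infinite volume.

For large $m$ there is only one [DHYZ25], and the Dirichlet form satisfies a logarithmic Sobolev inequality uniformly in the volume [BD24]. For very negative $m$ there are at least two phases [FSS76, CGW22]. We ask whether they can coexist along a surface.

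Without noise they can, since (1.2) then has the stationary front $\sqrt{|m|/\lambda}\,\tanh(\sqrt{|m|/2}\,x_1)$. They also can on the lattice $\mathbb Z^3$ at low temperature, where Dobrushin [Dob72] and van Beijeren [vB75] constructed Ising states with a rigid interface. In two dimensions there are no such states [Aiz80]. For the lattice $\varphi^4$ model, the translation invariant states and the supercritical phase are analysed in [GPPS22, GPPS25].

In the three-dimensional continuum, capillary wave theory [BLS65] predicts that the interface fluctuates like a two-dimensional free field. Its width should be of order $\sqrt{\log\ell}$ in a system of size $\ell$, and no state with an interface should survive the limit. Such statements are theorems for effective models in which the interface is a graph by definition [BLL75, FS81]. For the Ising model on $\mathbb Z^3$, roughness near the critical point is a long-standing conjecture. We know of no earlier proof of roughness at positive temperature for a three-dimensional model with two bulk phases.

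The Mermin–Wagner argument does not apply directly. A deformation of space which lifts the interface also deforms the bulk, at a cost which grows with $\ell$. For $\Phi^4_3$ there is the further difficulty that no suitable quasi-invariance is known (compare [ZZ18, Remark 1.7]).

Let $\vartheta x=(-x_1,x_2,x_3)$. For a bounded function $h$ on $\mathbb R^3$, let $\mathcal G(h)$ be the set of limit points of $\mu_{L,h}$ as $L\to\infty$ along powers of two, with $h$ restricted to $[-L/2,L/2)^3$. This set is not empty, and the mean of each $\nu\in\mathcal G(h)$ is a bounded function $M_\nu$. Our main result is the following.

**Theorem 1.1** *For every $\lambda>0$ and $m\in\mathbb R$ there is $C>0$ with the following property. Let $\ell\ge2$, $h\circ\vartheta=-h$, $|h|\le1$, and $|h(x)|\le|x_1|/\ell$ for $|x|\le\ell$. Then every $\nu\in\mathcal G(h)$ satisfies*
$$|M_\nu(x)|\le C\,\frac{1+|x_1|}{\sqrt{\log\ell}}\qquad\text{for a.e. }|x|\le\ell/2.$$

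The field has no pointwise values, so we impose boundary conditions through $h$. The two standard ways to force an interface are
$$h^\Lambda(x)=\tanh(x_1)1_{\Lambda^c}(x),\qquad h^\ell(x)=\tanh(x_1/\ell).$$
The first is a Dobrushin boundary condition outside a bounded $\vartheta$-symmetric Borel set $\Lambda$. The second is a gravitational field of strength $1/\ell$.

**Theorem 1.2** *The sets $\mathcal G(h^\Lambda)$ and $\mathcal G(h^\ell)$ consist of single measures $\nu^\Lambda$ and $\nu^\ell$. These converge as $\Lambda$ exhausts $\mathbb R^3$ and as $\ell\to\infty$, respectively. The limits are invariant under all translations and under $\phi\mapsto-\phi$.*

The next result confirms that the two phases are present and limits the roughness. The spontaneous magnetisation $M^*$ is the infimum of the mean over all positive constant fields. It is positive for very negative $m$. The mean of $\nu^\ell$ is an odd function $M^\ell(x_1)$. Let $\bar\phi_w$ be the average of $\phi$ over the column $[-w,w]\times[0,1]^2$.

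**Theorem 1.3** *For $4\le w\le\ell$,*
$$M^\ell(w)\ge M^*-C\,\frac{\ell}{w^2},\qquad \nu^\ell\big(\bar\phi_w^{\,2}\big)\le C\,\frac{\log\ell}{w}.$$

Thus the mean profile is flat on scales much smaller than $\sqrt{\log\ell}$. A column much taller than $\log\ell$ has average close to $0$, and not to $\pm M^*$.

**Remark 1.4** The proof starts from two sum rules for the correlations along the interface. For classical fluids they were derived formally by Wertheim [Wer76] and by Triezenberg and Zwanzig [TZ72]. We establish them by bending the interface into a sphere and comparing translations of the sphere with changes of its radius. The only quantitative input is that the surface tension is finite. Reflection positivity then turns the sum rules into a lower bound on the fluctuations, as in Coleman's theorem [Col73]. The reflection argument which transfers this bound to boundary conditions goes back to [vB75, MM77].

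**Remark 1.5** We do not prove a matching upper bound $\sqrt{\log\ell}$ on the width, and we do not identify the limits in Theorem 1.2 with the even mixture of the two phases. We expect that arbitrary boundary conditions also give only translation invariant states. Our method covers those of Proposition 5.3.

Section 2 recalls the lattice approximation. Section 3 bounds the surface tension uniformly in the lattice spacing. Section 4 constructs the infinite volume states. Section 5 derives the sum rules and proves the theorems. Appendix A collects correlation inequalities, and Appendix B treats the Wick square.

**Notations:** $B(x,r)$ is a Euclidean ball, $B_r=B(0,r)$ and $\hat x=x/|x|$. We write $\phi(f)=\int f\phi$ and $\langle F;G\rangle$ for a covariance. Constants $c,C>0$ depend on $\lambda$, $m$ and an upper bound for the external fields, unless stated otherwise.

## 2 Lattice approximation

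Let $L$ and $1/\varepsilon$ be powers of two. On $(\varepsilon\mathbb Z/L\mathbb Z)^3$, an integral is $\varepsilon^3$ times a sum, $\nabla$ and $\Delta$ are the lattice operators, and $|x|^{-1}$ means $(|x|\vee\varepsilon)^{-1}$. External fields are replaced by their cell averages. For a potential $V\ge0$, let $\langle\cdot\rangle_{V,h}$ be the measure with density
$$\frac1{Z_V(h)}\exp\Big(-\int\big(\tfrac12|\nabla\phi|^2+\tfrac12(m+a_\varepsilon+V)\phi^2+\tfrac\lambda4\phi^4-h\phi\big)\Big).$$
Here $a_\varepsilon=-3\lambda G_\varepsilon(0)+6\lambda^2\int G_\varepsilon^3$, where $G_\varepsilon$ is the kernel of $(1-\Delta)^{-1}$ on $\varepsilon\mathbb Z^3$. Put $M_{V,h}(x)=\langle\phi_x\rangle_{V,h}$, and omit $V$ when it vanishes.

Let $S_n$ be the two-point function for $V=h=0$ with $m$ replaced by $n$. Let $C_n$ be the kernel of $(n-\Delta)^{-1}$, and $C_0$ that of $(-\Delta)^{-1}$ on functions of mean zero. We use four known results.

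**(I)** For fixed $L$ and any $m$, the lattice measures with $V=h=0$ converge as $\varepsilon\to0$ to $\mu_{L,0}$, the invariant measure of (1.2), and $\int S_m$ stays bounded [Par77, HM18, GH21, HS22]. We have $\mu_{L,h}\propto e^{\phi(h)}\mu_{L,0}$.

**(II)** For all $m$ and $H$ there is $C$ such that $\mu_{L,0}(e^{H\int\phi})\le e^{CL^3}$ for all $L$. This is ultraviolet stability [SS76, BG20].

**(III)** There is $n_0$ such that, uniformly in $\varepsilon$, $L$ and $n\ge n_0$,
$$\|S_n-C_n\|_\infty\le C,\qquad\|S_n-C_n\|_1\le Cn^{-3/2}.$$
This is [BFS83, Theorem 6.1] after rescaling lengths by $\sqrt n$; see also [BD24, Section 4].

**(IV)** There are arbitrarily large masses $m_*$ for which $\mu_{L,0}$ converges, as $L\to\infty$, to a measure $\nu_*$ invariant under all isometries of $\mathbb R^3$. See [DHYZ25], where Section 1.2 explains that large mass is equivalent to small coupling.

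We fix such an $m_*>\max(m,n_0)$. Lattice estimates are meant for $\varepsilon\le\varepsilon_0(L)$, and we always let $\varepsilon\to0$ before $L\to\infty$. Labels (A1)–(A6) refer to Appendix A.

**Lemma 2.1** *For $V\ge0$ and bounded $h$,*
$$|M_{V,h}|\le C,\qquad0\le\langle\phi_x;\phi_y\rangle_{V,h}\le C(1+|x-y|^{-1}).\tag{2.1}$$
*Moreover, $S_n(0)-S_{m_*}(0)$ is bounded for each fixed $n\le m_*$.*

*Proof.* By (A1), $|M_{V,h}|$ is at most the mean in the constant field $\|h\|_\infty$. This mean is bounded by (I), (II) and convexity of $\log Z$. By (I) and (II), the spatial average $\bar S_n$ of $S_n$ is also bounded.

The infrared bound (A6) says that $C_0-S_n+\bar S_n$ is positive definite. Its absolute value is therefore at most its value at $0$, which by (A1) and (III) is at most
$$C_0(0)-S_{m_*}(0)+C\le C.$$
Thus $|S_n-C_0|\le C$. Now use (A3). $\square$

Differentiating in the field gives, for bounded $h,h'$,
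$$\Big|\log\frac{Z(h)}{Z(h')}\Big|\le C\|h-h'\|_1,\qquad|M_h(x)-M_{h'}(x)|\le C\int\big(1+|x-y|^{-1}\big)|h-h'|(y)\,dy.\tag{2.2}$$
In particular, $\phi(f)$ has uniformly bounded exponential moments for bounded $f$ of compact support. All families of measures below are therefore tight, and their moments and Laplace functionals pass to limits, as do (2.1), (2.2) and the correlation inequalities.

## 3 A uniform estimate

In this section we bound the cost of cutting space along a sphere $\Sigma$ of radius $R\ge1$, with $L\ge8R$. Write $\varepsilon=2^{-J}$. For $0\le j\le J$, let $\Sigma_j$ be the set of sites within distance $2^{-j}$ of $\Sigma$. Its volume is at most $CR^22^{-j}$, and $\Sigma_J$ separates the inside of $\Sigma$ from the outside. A superscript $\Sigma$ indicates the condition $\phi=0$ on $\Sigma_J$.

**Proposition 3.1** *If $h$ is bounded and $|h'|\le h$, then*
$$0\le\log\frac{Z(h)}{Z(h')}-\log\frac{Z^\Sigma(h)}{Z^\Sigma(h')}\le CR^2.$$

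*Proof.* When $V$ increases by $dV$, the quantity $\log(Z_V(h)/Z_V(h'))$ decreases by
$$\tfrac12\int\big(\langle\phi_x^2\rangle_{V,h}-\langle\phi_x^2\rangle_{V,h'}\big)\,dV(x)\,dx.$$
By (A.2), this lies between $0$ and $\frac12\int M_{V,h}^2\,dV$. We raise $V$ from $0$ to $\infty\cdot1_{\Sigma_J}$ in stages. Throughout the process, $M=M_{V,h}$ decreases by (A1).

Let $n_j=A4^j$, with $A\ge\max(n_0,|m|)$ to be chosen. In stage $j=0,\dots,J$ we raise $m+V$ to $n_j$ on $\Sigma_j$. Let $b_j$ be the maximum of $M$ on $\Sigma_j$ at the start of stage $j$.

After stage $j$, the function $U=n_j-m-V$ vanishes on $\Sigma_j$ and satisfies $0\le U\le2n_j$. By (A5), (III) and (2.1),
$$M(x)\le S_{n_j}*(h+UM)(x)\le Cn_j^{-1/2}+2n_j\int_{\Sigma_j^c}C_{n_j}(x-y)M(y)\,dy.$$
Let $x\in\Sigma_{j+1}$. Points of $\Sigma_i\setminus\Sigma_{i+1}$ with $i<j$ are at distance at least $2^{-i-2}$ from $x$. Points outside $\Sigma_0$ are at distance at least $1/2$. Chebyshev's inequality gives $n\int_{|y|\ge r}C_n\le6/(nr^2)$. Hence
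$$b_{j+1}\le CA^{-1/2}2^{-j}+CA^{-1}\sum_{i<j}4^{i-j}b_i.$$
For large $A$, induction yields $b_j\le C2^{-j}$. Stage $j$ therefore costs at most
$$Cn_j\cdot R^22^{-j}\cdot b_j^2\le CR^22^{-j},$$
which is summable.

It remains to raise the value $n$ of $m+V$ on $\Sigma_J$ from $n_J$ to infinity. For $x\in\Sigma_J$, integration by parts in $\phi_x$ gives
$$(6\varepsilon^{-2}+a_\varepsilon+n)M(x)+\lambda\langle\phi_x^3\rangle=h(x)+\varepsilon^{-2}\sum_{y\sim x}M(y).$$
Here $\langle\phi_x^3\rangle\ge0$, $6\varepsilon^{-2}+a_\varepsilon\ge0$ and $M(y)\le b_{J-1}\le C\varepsilon$. Thus $M(x)\le C/(\varepsilon n)$. The last stage costs at most $CR^2\varepsilon\int_{n_J}^\infty(\varepsilon n)^{-2}dn\le CR^2\varepsilon$. $\square$

**Corollary 3.2** *If $h$ is bounded, $h\le0$ inside $\Sigma$ and $h\ge0$ outside, then*
$$0\le\log\frac{Z(|h|)}{Z(h)}\le CR^2.$$

*Proof.* Changing the sign of $\phi$ inside $\Sigma$ shows that $Z^\Sigma(h)=Z^\Sigma(|h|)$. Apply Proposition 3.1 to the pair $|h|,h$. $\square$

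## 4 Existence of the interface states

We first need rotation invariance at arbitrary mass. The method is the classical one of starting from a weakly coupled theory and lowering the mass in a large region (compare [SS76]). Proposition 3.1 identifies the result with the periodic limit.

**Proposition 4.1** *For every constant field $H>0$, the measures $\mu_{L,H}$ converge to a measure $\nu_H$. It is invariant under all isometries and reflection positive with respect to every plane.*

*Proof.* Constants in this proof may depend on $H$ and on the test function $f$ below. Let $u\in C_c^\infty(\mathbb R^3)$ with $0\le u\le1$, and put $v=1-u^2$ and $\kappa=m_*-m$. For $t\in[0,1]$, let $\langle\cdot\rangle^t$ have potential $t\kappa v$ and field $H(1-tv)$.

At $t=0$ this is the homogeneous system. At $t=1$, by Lemma B.1, it converges to
$$\nu^{(u)}\propto\exp\big(\tfrac\kappa2Q_u+H\phi(u^2)\big)\,\nu_*,$$
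which depends on $u$ covariantly under isometries.

Let $f\ge0$ be bounded with compact support, and let $M^t_f$ be the mean when $f$ is added to the field. By (A1), (A2) and (2.1),
$$0\le-\partial_tM_f^t(x)\le C\int v(y)\langle\phi_x;\phi_y\rangle^t\,dy\le-C\,\partial_tM_0^t(x).$$
Integrating in $t$ and in the strength of $f$ gives
$$0\le\log\langle e^{\phi(f)}\rangle^0-\log\langle e^{\phi(f)}\rangle^1\le C\int f\,(M_0^0-M_0^1).\tag{4.1}$$

Suppose that $u=1$ on $B(x,3R)$. By (A1), $M_0^1(x)$ is at least the mean at $x$ in any ball of radius $R$ containing $x$, with field $H$ and zero boundary condition. Averaging over the centre of the ball gives
$$M_0^1(x)\ge|B_R|^{-1}\int_{B_R}M_H^\Sigma,\qquad\Sigma=\partial B_R.$$
Apply Proposition 3.1 with $h=H$ and $h'=H-\delta1_{B_R}$, where $0<\delta<H$. Convexity of $\log Z$ and (A1) give
$$\delta\int_{B_R}M_H^\Sigma\ \ge\ \log\frac{Z^\Sigma(h)}{Z^\Sigma(h')}\ \ge\ \delta|B_R|M_{H-\delta}-CR^2.$$
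By (A2), $M_{H-\delta}\ge(1-\delta/H)M_H$, and $M_H=M_0^0$. The choice $\delta=R^{-1/2}$ shows that $M_0^0-M_0^1(x)\le CR^{-1/2}$.

By (4.1), every limit point of $\mu_{L,H}$ is the limit of $\nu^{(u)}$ along any sequence of cutoffs equal to $1$ on balls exhausting $\mathbb R^3$. Hence the limit point is unique and invariant under isometries. It inherits reflection positivity for coordinate planes from the lattice, and so has it for all planes. $\square$

For $H<0$ we define $\nu_H$ by changing the sign of $\phi$. Call $h$ *admissible* if $|h|\le1$ and $h$ equals a constant $H\ne0$ outside a compact set. Then $\mathcal G(h)$ consists of the single measure
$$\nu_h\propto e^{\phi(h-H)}\nu_H.$$
These measures are covariant under isometries and stochastically increasing in $h$. From now on $M_h$ denotes the mean of $\nu_h$. By (2.2), applied to translates of $h$, it has a continuous version.

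A *profile* is a smooth, odd, nondecreasing function $k:\mathbb R\to[-1,1]$ such that
$$N=\int|t|k'(t)\,dt=\int\big(k(\infty)-|k(t)|\big)\,dt<\infty.$$
Let $\bar M_\rho(t)$ be the mean at $te_1$ for the field equal to $k(x_1)$ on $B(te_1,\rho)$ and to $1$ elsewhere. By (A1), it is nondecreasing in $t$ and nonincreasing in $\rho$. Put $\bar M=\lim_{\rho\to\infty}\bar M_\rho$.

If $|h|\le1$ and $h(y)=k(y_1)$ on $B(x,\rho)$, then (A1) and symmetry give
$$-\bar M_\rho(-x_1)\le M_\nu(x)\le\bar M_\rho(x_1)\tag{4.2}$$
for every $\nu\in\mathcal G(h)$ for which $x$ is a Lebesgue point of $M_\nu$. In particular, $\bar M(t)+\bar M(-t)\ge0$.

**Proposition 4.2** *We have $\bar M(t)=-\bar M(-t)$ for a.e. $t$ with $k'(t)>0$. Moreover, for $\rho\ge6$,*
$$\int k'\,(\bar M_\rho-\bar M)\le\frac{C(1+N)}{\rho}.$$

*Proof.* Let $R=\rho/6$. For $R\le r\le2R$, let $h_r(x)=k(|x|-r)$ on $B_{3R}$ and $h_r=1$ elsewhere. Put $F(r)=\log\nu_1(e^{\phi(h_r-1)})$.

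By Corollary 3.2, replacing $h_r$ by $|h_r|$ changes $F$ by at most $CR^2$. By (2.2), replacing $|h_r|$ by $k(\infty)$ on $B_{3R}$ changes it by at most $CNR^2$. The resulting field does not depend on $r$. Hence
$$|F(2R)-F(R)|\le C(1+N)R^2.$$

For $x\in B_{3R}$ we have $h_r(y)\ge k(y\cdot\hat x-r)$ for all $y$, and $h_r=1$ outside $B(x,\rho)$. Covariance and (A1) give $M_{h_r}(x)\ge\bar M_\rho(|x|-r)$. Therefore
$$-F'(r)=\int_{B_{3R}}k'(|x|-r)M_{h_r}(x)\,dx\ \ge\ 4\pi r^2\int k'\bar M_\rho-CNR.$$
Integrating in $r$ yields $\int k'\bar M_\rho\le C(1+N)/\rho$, and so $\int k'\bar M\le0$.

Since $k'$ is even and $\bar M(t)+\bar M(-t)\ge0$, this integral vanishes. Both claims follow. $\square$

**Corollary 4.3** *Let $k'>0$ everywhere, $|h|\le1$, and $h=k(x_1)$ outside a compact set. Then $\mathcal G(h)$ is a single measure. It is also the limit of the admissible states obtained by replacing $h$ with $1$ outside balls exhausting $\mathbb R^3$.*

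*Proof.* First let $h=k(x_1)$. Every element of $\mathcal G(h)$ lies between the two monotone limits obtained with the values $-1$ and $1$ outside large balls. These limits are stochastically ordered, and they have the same mean by Proposition 4.2. Hence they coincide. The general case follows by tilting with $e^{\phi(h-k(x_1))}$. $\square$

## 5 Identification of the capillary waves

Fix a smooth odd function $\psi$ with $0\le\psi'\le1$, such that $\psi(t)=t$ on $[-3,3]$ and $\psi$ is constant on $[4,\infty)$. For $w\ge1$ and $0<\gamma\le1/(4w^2)$, consider the profile
$$k(t)=\gamma w\,\psi(t/w).\tag{5.1}$$
It has $g:=k(\infty)\le4\gamma w\le1$ and $N\le4$. Set
$$\alpha=\int k'\,d\bar M=-\int k''\bar M.$$
By (2.1) and Proposition 4.2,
$$2\gamma\bar M(2w)\le\alpha\le C\gamma.\tag{5.2}$$
The constants in the next two statements do not depend on $\gamma$ or $w$.

**Lemma 5.1** *There is a rotation invariant, reflection positive covariance function $K$ on $\mathbb R^2$ such that*
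$$0\le K(y)\le C(\gamma w)^2(1+|y|^{-1}),\qquad\int K(y)\,dy=\alpha,\qquad\int|y|^2K(y)\,dy\le C.$$

*Proof.* For $r>4w$, consider the droplet field $h_r(x)=k(|x|-r)$. It is admissible, and $f_r=h_r-g$ is smooth with compact support. Let $M_r$ and $\Gamma_r$ be the mean and the covariance kernel of $\nu_{h_r}$. Put
$$F(r)=\log\nu_g(e^{\phi(f_r)}),\qquad\mathcal K_r(x,y)=\Gamma_r(x,y)\,k'(|x|-r)\,k'(|y|-r)\ge0.$$
Corollary 3.2 and (2.2) give $|F(r)|\le Cr^2$. Inside integrals over $x$, we evaluate $k'$ and $k''$ at $|x|-r$.

*Step 1: two identities.* Differentiating in the radius gives
$$F'(r)=-\int k'M_r\,dx,\qquad F''(r)=\iint\mathcal K_r+\int k''M_r\,dx.$$
On the other hand, $\log\nu_g(e^{\phi(f_r(\cdot-a))})$ does not depend on $a\in\mathbb R^3$. Its Laplacian at $a=0$ therefore vanishes. Since $\nabla f_r=k'\hat x$ and $\Delta f_r=k''+2k'/|x|$, this means that
$$\iint\mathcal K_r(x,y)\,\hat x\cdot\hat y=-\int\Big(k''+\frac{2k'}{|x|}\Big)M_r\,dx.\tag{5.3}$$
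Subtracting, we obtain
$$I(r):=\iint\mathcal K_r(x,y)(1-\hat x\cdot\hat y)=F''(r)-\frac2rF'(r)+2\int k'M_r\Big(\frac1{|x|}-\frac1r\Big)dx.$$
The last term is at most $CN$ in absolute value.

Average $I$ against $R^{-1}\chi(r/R)$, where $\chi$ is a smooth probability density supported in $(1,2)$, and move the derivatives from $F$ onto $\chi$. Since $|F(r)|\le Cr^2$, the average is at most $C$ for all large $R$. Hence there is a sequence $r\to\infty$ along which
$$0\le I(r)\le C.\tag{5.4}$$

*Step 2: the planar limit.* Translate $\nu_{h_r}$ so that $re_1$ becomes the origin. The fields $k(|x+re_1|-r)$ decrease to $k(x_1)$, locally uniformly. The translated measures thus converge to a measure $\omega$.

By (A1) and (2.2), all limit points of $M_r((r+t)e_1)$ lie between $-\bar M(-t)$ and $\bar M(t)$. By Proposition 4.2,
$$M_r((r+t)e_1)\to\bar M(t)\quad\text{for a.e. }t\text{ with }k'(t)>0.\tag{5.5}$$

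Each droplet measure is invariant under the isometries fixing its centre. Since $f_r$ is radial, it is also reflection positive for every plane through the centre. Every isometry of the variables $(x_2,x_3)$ is a locally uniform limit of isometries fixing the centre $-re_1$. So, using (2.1), $\omega$ is invariant under these isometries and reflection positive for the planes parallel to $e_1$.

Let $K$ be the covariance under $\omega$ of the two-dimensional field
$$X(y)=\int k'(t)\,\phi(t,y)\,dt.$$
It is rotation invariant and reflection positive. Its pointwise bound follows from (2.1).

*Step 3: the sum rules.* Let $q_r$ be the image of the positive measure $(4\pi r^2)^{-1}\mathcal K_r(x,y)\,dx\,dy$ under $(x,y)\mapsto r|\hat x-\hat y|$. By rotation invariance, we may compute $q_r$ with $r\hat x$ restricted to a cap of unit area around $re_1$, dropping the factor $(4\pi r^2)^{-1}$.

The translated covariances converge weakly and are dominated as in (2.1). Therefore $q_r$ converges vaguely to the image of $K(y)\,dy$ under $y\mapsto|y|$.

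Since $|\hat x-\hat y|^2=2(1-\hat x\cdot\hat y)$, the second moment of $q_r$ is $I(r)/2\pi$. By (5.4), this gives the bound on $\int|y|^2K$. It also shows that no mass escapes to infinity. Finally, $k''$ vanishes wherever $k'$ does, so (5.3)–(5.5) show that the total mass of $q_r$ tends to $-\int k''\bar M=\alpha$. $\square$

**Proposition 5.2** *For the profile (5.1) and $\rho\ge6$,*
$$\bar M_\rho(w)\le\frac{Cw}{\sqrt{\log(1/\gamma)}}+\frac C{\gamma\rho}.$$

*Proof.* We first bound $\alpha$, which we may assume positive. The Källén–Lehmann theorem [GJ87, Theorem 6.2.4] represents a Euclidean invariant, reflection positive two-point function, away from the origin, as a positive mixture of free covariances. Since $K$ is an integrable function, there is neither a constant term nor a contact term. Thus
$$\hat K(p)=\int_{(0,\infty)}\frac{\sigma(dE)}{|p|^2+E^2}$$
for a positive measure $\sigma$. Lemma 5.1 states that
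$$\int E^{-2}\sigma(dE)=\alpha,\qquad\int E^{-4}\sigma(dE)=\frac14\int|y|^2K(y)\,dy\le C_1.$$
By (5.2), we may enlarge $C_1$ so that $\alpha\le C_1\gamma$.

Apply Jensen's inequality to the probability measure $\alpha^{-1}E^{-2}\sigma(dE)$ and the convex function $z\mapsto(1+|p|^2z)^{-1}$, with $z=E^{-2}$. This gives
$$\hat K(p)\ge\frac{\alpha^2}{\alpha+C_1|p|^2}.$$

Now test $K$ against the indicator function of the unit square. The pointwise bound in Lemma 5.1 gives
$$C(\gamma w)^2\ge\int_{|p|\le1}\frac{\alpha^2\,dp}{\alpha+C_1|p|^2}=\frac{\pi\alpha^2}{C_1}\log\Big(1+\frac{C_1}\alpha\Big)\ge\frac{\pi\alpha^2}{C_1}\log\frac1\gamma.$$
By (5.2), $\bar M(2w)\le Cw/\sqrt{\log(1/\gamma)}$.

Finally, $k'=\gamma$ on $[w,2w]$. Monotonicity and Proposition 4.2 give
$$\bar M_\rho(w)\le\frac1w\int_w^{2w}\bar M_\rho\le\bar M(2w)+\frac C{\gamma w\rho}.\qquad\square$$

**Proposition 5.3** *Let $\ell\ge2$, $|h|\le1$ and $h+h\circ\vartheta\ge0$. Suppose that $|h-h\circ\vartheta|\le2|x_1|/\ell$ on $B_\ell$. Then every $\nu\in\mathcal G(h)$ satisfies*
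$$|M_\nu(x)-M_\nu(\vartheta x)|\le C\,\frac{1+|x_1|}{\sqrt{\log\ell}}\qquad\text{for a.e. }x\in B_{\ell/2}.$$

*Proof.* By (2.1), we may assume that $\ell$ is large and $0<x_1\le\sqrt{\log\ell}$. Take
$$w=\max(1,x_1),\qquad\gamma=\ell^{-1/3},\qquad\rho=\ell^{2/3}/2.$$
Let $\tilde h(y)=k(y_1)$ on $B_\ell\cap\{|y_1|\le\ell^{2/3}\}$, and $\tilde h(y)=\operatorname{sgn}(y_1)$ elsewhere. This field is odd.

For $0\le t\le\ell^{2/3}$ we have $k(t)\ge\gamma\min(t,1)\ge t/\ell$. Hence $|h-h\circ\vartheta|\le2\tilde h$ on $\{y_1>0\}$. Inequality (A.3) bounds $|M_\nu-M_\nu\circ\vartheta|$ on this half-space by $2M_{\tilde\nu}$, for some $\tilde\nu\in\mathcal G(\tilde h)$.

Since $\tilde h(y)=k(y_1)$ on $B(x,\rho)$, the comparison behind (4.2) gives
$$|M_\nu(x)-M_\nu(\vartheta x)|\le2\bar M_\rho(w)$$
whenever $x$ is a Lebesgue point of $M_\nu-M_\nu\circ\vartheta$. Apply Proposition 5.2. $\square$

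*Proof of Theorem 1.1.* For odd $h$, the mean $M_\nu$ is odd. The claim is therefore a special case of Proposition 5.3. $\square$

*Proof of Theorem 1.2.* Corollary 4.3 gives uniqueness. It also shows that the states are covariant under translations.

*Convergence.* Both families of fields are odd. On $\{x_1>0\}$ they are nonnegative and decrease as $\Lambda$ or $\ell$ increases. Let $s=(\phi+\phi\circ\vartheta)/\sqrt2$ and $d=(\phi-\phi\circ\vartheta)/\sqrt2$, tested against nonnegative functions on this half-space.

By (A.4), the moments of $d$ decrease and those of $s$ increase. They are bounded, so they converge. The last inequality in (A.4) shows that the mixed moments converge too. The limit of $\nu^\Lambda$ does not depend on the exhausting sequence. Hence both limits are invariant under translations in $x_2$ and $x_3$.

*Invariance in $x_1$.* Let $h$ be $h^\ell$ or $h^{B_\ell}$. It is odd and nondecreasing in $x_1$, and it is $\ell^{-1}$-Lipschitz on $B_\ell$. Let $\vartheta_c$ be the reflection in the plane $x_1=c$, where $0\le c\le\ell/2$. Then
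$$h+h\circ\vartheta_c\ge0,\qquad h-h\circ\vartheta_c\ge0\ \text{ on }\{x_1>c\}.$$
Both inequalities persist if $h$ is replaced by $1$ outside a large ball centred at $ce_1$. We translate this admissible field by $-ce_1$ and apply Proposition 5.3 with $\ell/2$ in place of $\ell$. Then (A.5) gives, for every Lipschitz cylinder function $G$,
$$\big|\nu(G)-\nu\big(G(\phi\circ\vartheta_c)\big)\big|\le\frac{C_{G,c}}{\sqrt{\log\ell}}$$
for the corresponding state $\nu$ and large $\ell$. By Corollary 4.3, the same bound holds for the element of $\mathcal G(h)$.

The limits are therefore invariant under every $\vartheta_c$ with $c\ge0$, and so under translations in $x_1$. They are also invariant under $\phi\mapsto-\phi\circ\vartheta$, and hence under $\phi\mapsto-\phi$. $\square$

*Proof of Theorem 1.3.* The mean $M^\ell$ is nondecreasing by (A1) and covariance. We take its right continuous version.

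Let $B=B(\frac w2e_1,\frac w4)$ and $g=\tanh(w/4\ell)$, so that $h^\ell\ge g$ on $B$. The function
$$F(t)=\log\nu_1\big(e^{(t-1)\phi(1_B)}\big)$$
is convex. By (A1), $F'(t)\ge|B|M^*$ for $0<t\le1$. By Corollary 3.2, $F(-g)\ge F(g)-Cw^2$. Hence
$$-F'(-g)\ge\frac{F(-g)-F(0)}g\ge|B|M^*-\frac{Cw^2}g.$$
The left side is the integral over $B$ of the mean for the field equal to $g$ on $B$ and to $-1$ elsewhere. This field lies below $h^\ell$, so the left side is at most $|B|M^\ell(w)$. Since $g\ge cw/\ell$, the first inequality follows.

For the second, let $K_w\ge0$ be the covariance of the field $\frac1{2w}\int_{-w}^w\phi(t,y)\,dt$ under $\nu^\ell$. This field is centred. For a bounded set $D\subset\mathbb R^2$ and $0<\delta\le1$,
$$h^\ell+\frac{c\delta}\ell\,1_{[-w,w]\times D}\le h^\ell(\cdot+\delta e_1).$$
Compare the expectations of $\bar\phi_w$ for these two fields. The right-hand one is at most $C\delta/w$, by (2.1) and covariance. Differentiating at $\delta=0$ and letting $D\uparrow\mathbb R^2$ gives $\int K_w\le C\ell/w^2$.

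On the torus, $h^\ell$ depends only on $x_1$. So (A6) applies in the directions $x_2,x_3$, with each line parallel to $e_1$ regarded as one spin. Together, the two bounds give
$$\hat K_w(p)\le C\min\Big(\frac\ell{w^2},\frac1{w|p|^2}\Big).$$
Integrating against the squared modulus of the Fourier transform of $1_{[0,1]^2}$ yields $\nu^\ell(\bar\phi_w^{\,2})\le Cw^{-1}\log\ell$. $\square$

## Appendix A: Correlation inequalities

All statements concern the lattice measures. For (A1) and (A2), see [FFS92, Chapter 12].

**(A1)** (FKG, Griffiths) The measure $\langle\cdot\rangle_{V,h}$ is stochastically increasing in $h$. If $h\ge0$, moments are nonnegative, increasing in $h$ and decreasing in $V$.

**(A2)** (GHS) If $h\ge0$, then $\langle\phi_x;\phi_y\rangle$ is decreasing in $h$, and $\langle\phi_x;\phi_y^2\rangle\le2\langle\phi_y\rangle\langle\phi_x;\phi_y\rangle$.

**(A3)** (Ding–Song–Sun [DSS23]; see [BD24, Section 2] for $\varphi^4$) For every real $h$ and every $V\ge0$,
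$$0\le\langle\phi_x;\phi_y\rangle_{V,h}\le S_m(x-y).$$

**(A4)** (Ellis–Monroe [EM75]) Consider two fields $s,d$ with ferromagnetic quadratic actions, the interaction $\frac\lambda8\int(s^4+6s^2d^2+d^4)$ and external fields $h_s,h_d$. Some sites may carry only an $s$ variable with an even potential. Let $(s',d')$ be an independent system which differs only in its fields. If $|h_d'|\le h_d$ and $|h_s|\le h_s'$, then
$$\text{all joint moments of }\ d+d',\ \ d-d',\ \ s'+s,\ \ s'-s\ \text{ are nonnegative.}\tag{A.1}$$
Indeed, in these four variables the pair couplings and the fields are nonnegative. The only single-site term that is not even in each variable is a positive multiple of their product in the exponent. Expanding the exponential proves (A.1).

We use (A.1) in two ways.

*Two copies.* Take independent fields $\phi,\tilde\phi$ with external fields $h\ge|\tilde h|$, and let $s,d=(\phi\pm\tilde\phi)/\sqrt2$. Applied to two copies of this pair, (A.1) gives $\langle s_xd_x\rangle\le\langle s_x\rangle\langle d_x\rangle$. Also $\langle s_xd_x\rangle\ge0$, by Griffiths' inequality for the signs given $|s|$ and $|d|$. Therefore
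$$0\le\langle\phi_x^2\rangle_{V,h}-\langle\phi_x^2\rangle_{V,\tilde h}\le M_{V,h}(x)^2.\tag{A.2}$$

*Folding.* Let $s,d=(\phi\pm\phi\circ\vartheta)/\sqrt2$ on $\{0<x_1<L/2\}$, and count the spins on the two fixed planes as $s$ variables. If $\tilde h$ is odd, $h+h\circ\vartheta\ge0$, and $|h-h\circ\vartheta|\le2\tilde h$ on this half of the torus, then (A.1) gives there
$$|M_h(x)-M_h(\vartheta x)|\le2M_{\tilde h}(x).\tag{A.3}$$

Next let $h,h'$ be odd, with $h\ge h'\ge0$ on this half. Let $F$ be a monomial in $s$ and $G$ a monomial in $d$. Then $G\pm G'$ and $F'\pm F$ are polynomials with nonnegative coefficients in the variables of (A.1). Expanding the expectations of $G-G'$, $F'-F$, $(G+G')(F'-F)$ and $(G-G')(F'+F)$ gives
$$\langle G\rangle'\le\langle G\rangle,\qquad\langle F\rangle\le\langle F\rangle',\qquad|\langle FG\rangle-\langle FG\rangle'|\le\langle G\rangle\langle F\rangle'-\langle G\rangle'\langle F\rangle.\tag{A.4}$$

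Finally, suppose only that $h\ge h\circ\vartheta$ on this half. Given $s$, the field $d$ is a ferromagnet in a nonnegative field, so it stochastically dominates $-d$. A monotone coupling shows that, for a Lipschitz cylinder function $G$ depending on $\phi$ in a $\vartheta$-symmetric bounded set $D$,
$$|\langle G(\phi)-G(\phi\circ\vartheta)\rangle_h|\le C_G\int_D|M_h-M_h\circ\vartheta|.\tag{A.5}$$

**(A5)** If $h\ge0$ and $U=n-m-V\ge0$, then $M_{V,h}\le S_n*(h+UM_{V,h})$.

This Simon–Lieb type inequality follows from the random walk representation [BFS82]. Let $\mathbf P_x$ be the law of the walk with generator $\Delta$, and let $\tau$ be its occupation density up to time $T$. Then
$$M_{V,h}(x)=\int_0^\infty dT\;\mathbf E_x\big[z_{V,h}(\tau)\,h(\omega_T)\big],\qquad z_{V,h}(\tau)=\big\langle e^{-\int[(m+a_\varepsilon+V)\tau+\lambda\tau^2+\lambda\tau\phi^2]}\big\rangle_{V,h}.$$
Kill the walk at rate $U$, and split it at the killing time if this occurs before $T$. The weights satisfy
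$$z_{V,h}(\tau_1+\tau_2)=z_{V,h}(\tau_1)\,z_{V+2\lambda\tau_1,h}(\tau_2).$$
By (A1), the second part of the walk contributes at most $M_{V,h}$. Also by (A1), $z_{V,h}(\tau_1)e^{-\int U\tau_1}\le z_{V+U,0}(\tau_1)$, and these last weights sum to $S_n$.

**(A6)** (Gaussian domination [FSS76]) For nearest neighbour gradient interactions on the torus and any common single-spin law, scalar or vector valued,
$$\langle e^{\phi(f)}\rangle\le e^{(f,C_0f)/2}\qquad\text{whenever }\int f=0.$$
In particular, the Fourier transform of the covariance is at most $\hat C_0(p)$ for $p\ne0$.

## Appendix B: Convergence of the Wick square

Here $\langle\cdot\rangle$ is the lattice measure with mass $m_*$ and $V=h=0$, and $S=S_{m_*}$. Limits are taken as $\varepsilon\to0$ and then $L\to\infty$.

**Lemma B.1** *For $u\in C_c^\infty(\mathbb R^3)$ there is $Q_u\in L^1(\nu_*)$, covariant under isometries, such that $\big(\phi,\int u^2(\phi^2-S(0))\big)$ converges in law to $(\phi,Q_u)$. All positive exponential moments of the second component are bounded.*

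*Proof.* The last claim follows from convexity, (A1) and Lemma 2.1.

We first show that $S$ nearly saturates the infrared bound at high frequencies. The skeleton inequalities [BFS83] state that
$$0\le\mathcal R(x):=\lambda\langle\phi_0\phi_x^3\rangle-3\lambda S(0)S(x)+6\lambda^2(S^3*S)(x)\le54\lambda^3\big[\big(S\,(S^2*S^2)\big)*S\big](x).$$
By (III) and Young's inequality, $\|\mathcal R\|_2\le C$. Integration by parts in $\phi_x$ gives, for $p\ne0$,
$$\big(\hat C_0(p)^{-1}+\beta(p)\big)\hat S(p)=1-\hat{\mathcal R}(p),\qquad\beta(p)=m_*+a_\varepsilon+3\lambda S(0)-6\lambda^2\widehat{S^3}(p).$$
By (III), $|\beta(p)|\le C\log(2+|p|)$. Together with (A6) and the Cauchy–Schwarz inequality, this yields, for $P\ge1$,
$$0\le L^{-3}\sum_{|p|>P}\big(\hat C_0-\hat S\big)(p)\le CP^{-1/2}.\tag{B.1}$$
The sum over all $p\ne0$ is bounded, by (III).

Let $\eta_\delta$ be a radial mollifier and $T_\delta=1-\hat\eta_\delta^2\ge0$. Put
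$$Y=\int u^2\phi^2-\int\big(\eta_\delta*(u\phi)\big)^2=(\phi,A\phi),\qquad A=uT_\delta u.$$
Subtracting the spatial average from $\phi$ changes $Y$ by $O(L^{-3/2})$ in $L^1$, so we may assume that this average vanishes.

Let $B=C_0^{1/2}AC_0^{1/2}$. Write $e^{tY}$ as a Gaussian average of exponentials of linear functions of $\phi$, and apply (A6). For $t=1/(4\|B\|_{HS})$ this gives
$$\langle e^{tY}\rangle\le\det(1-2tB)^{-1/2}\le Ce^{t\operatorname{tr}B}.$$
Hence $\langle(Y-\operatorname{tr}B)_+\rangle\le C\|B\|_{HS}$. Since $\langle Y\rangle\le\operatorname{tr}B$,
$$\big\langle|Y-\langle Y\rangle|\big\rangle\le C\|B\|_{HS}+2\big(\operatorname{tr}B-\langle Y\rangle\big).$$

Both terms vanish if we let $\delta\to0$ after the other limits. For the first, $\|B\|_{HS}\le\|T_\delta uC_0u\|_{HS}$, the kernel of $uC_0u$ converges in $L^2$, and $T_\delta\to0$ strongly. The second is the trace of $A(C_0-S)$ over the nonzero modes, which tends to $0$ by (B.1).

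It follows that the centred variables $\int(\eta_\delta*(u\phi))^2$ form a Cauchy family in $L^1(\nu_*)$, and that their limit $Q_u$ is the asserted limit in law. It is covariant because $\eta_\delta$ is radial and $\nu_*$ is invariant. $\square$
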